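\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{obs}[teo]{Remark}
\newtheorem{defi}[teo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title[Continuous symmetry breaking in gas models]{Continuous symmetry breaking in gas models: nematic and ferromagnetic order in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gases in $\R^d$, $d\ge3$, whose particles carry an orientation in the sphere $S^{N-1}$, $N\ge2$, and interact through a finite-range pair potential of Maier--Saupe or Heisenberg type. At high fugacity we prove: (1) long-range orientational order; (2) the existence of a continuum of translation-invariant Gibbs measures which break the $O(N)$ symmetry, and (3) the persistence of the order, with uniform bounds, under all sufficiently fine discretizations of space. The proof is probabilistic and uses neither reflection positivity nor expansions. It also gives low-temperature order for lattice $O(N)$ and nematic models with inhomogeneous ferromagnetic couplings, including the classical Heisenberg model on supercritical percolation.
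\end{abstract}
\maketitle

\section{Introduction}

Most of what is known rigorously about orientational order in gases concerns discretized models: either the particles sit on a lattice, or they are allowed only finitely many orientations. Fern\'andez, Groisman and Saglietti \cite{FGS} asked when such discretizations can be trusted. They proved that they can under a diluteness condition, which forces uniqueness of the Gibbs measure. In the ordered regime their question meets a prior difficulty, because the continuum model must first be shown to order. This paper deals with the two resulting problems.

\begin{description}
\item[Order in the continuum] The theories of Onsager \cite{On} and of Maier and Saupe \cite{MS} predict that a dense gas of molecules, free to point in any direction, selects a common axis. Both are of mean-field type. Does this happen for a finite-range pair potential, when neither positions nor orientations are discretized?
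\item[Order under discretization] If it does, is the ordered phase seen by the lattice approximations of the model, in a range of fugacities that does not depend on the mesh?
\end{description}

We answer both questions affirmatively in every dimension $d\ge3$. The simplest case of our main result concerns particles $(x,u)\in\R^3\times S^2$ with pair potential
\begin{equation}\label{eq:example}
\beta\,\1_{\{|x-y|\le r\}}\,\bigl(1-(u\cdot v)^2\bigr).
\end{equation}
This is a soft Widom--Rowlinson model with a continuum of species. We show that for every $\beta>0$ it has nematic long-range order at all large fugacities. The result also covers hard spheres with Heisenberg or Maier--Saupe couplings.

For continuum gases, the breaking of a \emph{finite} symmetry group goes back to Ruelle \cite{Ru}; see also \cite{GG,GH}. Nematic order with finitely many orientations was established in \cite{BKL,DiG}, among other works, and \cite{He} contains a recent account of this literature. These proofs rest on interfaces whose cost is proportional to their area. No such cost is available when orientations can turn gradually.

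For \emph{continuous} symmetries the standard tool is the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, adapted to lattice nematics in \cite{AZ}. It requires reflection positivity, and hence a regular lattice and special couplings. Ba\l aban's renormalization group \cite{Ba} dispenses with reflection positivity, but it too is set up for homogeneous lattice models. More flexible methods exist when the group is abelian \cite{FS,KK}, and in that case correlation inequalities allow one to treat plane-rotator ferrofluids \cite{RZ} and the XY model in random environments \cite{DaG}. The inequalities in question are not available for Heisenberg or nematic spins. Garban and Spencer \cite{GS} treat nonabelian groups without reflection positivity, but need a quenched disorder on the Nishimori line. To our knowledge, the breaking of a nonabelian continuous symmetry had not been proved for any continuum gas with a finite-range pair potential.

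Our argument has three ingredients.

\begin{itemize}
\item We represent each interaction by a Brownian path on the sphere, and condition on everything except an angle and some signs. This leaves an abelian model in a random environment. The embedding of XY models in $O(N)$ models is classical, and was combined with percolation ideas by Patrascioiu and Seiler \cite{PS}. The Brownian representation rests on a theorem of Hartman and Watson \cite{HW}; for the circle it is used in \cite{AHPS,DF}.
\item For the abelian model we prove a Gaussian bound on twists which needs the environment to be good only along a few tubes (Proposition \ref{prop:key}). It combines positivity of Fourier coefficients, in the spirit of the duality inequalities of \cite{FS,EL}, with the path estimator of \cite{AMMSS,GS}. That estimator uses random paths with exponential intersection tails, a notion due to \cite{BPP}.
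\item The environment is bad where the spins approach the axis of rotation, and nothing is known a priori about this set. We deal with it by induction on scales. If the spins are aligned on one scale, then on the next the environment is good for enough axes to determine a direction, and the twist bounds for these axes restore the alignment.
\end{itemize}

The restriction $d\ge3$ is necessary, by the Mermin--Wagner theorem for point processes \cite{Ri}. The symmetry we use rotates orientations and leaves positions fixed. Freely rotating hard rods do not have this symmetry, and our results do not apply to them.

\section{The basic setup}

\subsection{Orientations}

Throughout, $d\ge3$ and $N\ge2$. Orientations, also called spins, belong to $G=S^{N-1}$, endowed with the uniform probability measure $du$. We treat simultaneously two cases, each with its own distance, energy $U$ and order parameter $Q$:
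$$
\begin{array}{llll}
\text{polar:}&\dist(u,v)=|u-v|,&U(u,v)=1-u\cdot v,&Q(u)=u;\\[4pt]
\text{nematic:}&\dist(u,v)=\min_\pm|u\pm v|,&U(u,v)=1-(u\cdot v)^2,&Q(u)=\sqrt{\tfrac N{N-1}}\,\bigl(u\otimes u-\tfrac1NI\bigr).
\end{array}
$$
In both cases $\frac12\dist^2\le U\le\dist^2$, $|Q(u)|=1$ and $Q(u)\cdot Q(v)\ge1-2U(u,v)$.

\subsection{Gas models}

A configuration is a locally finite set of particles $(x,u)\in\R^d\times G$. The particles interact through the pair potential
\begin{equation}\label{eq:pot}
\Phi\bigl((x,u),(y,v)\bigr)=\phi(x,y)+h(x,y)\,U(u,v)^\alpha ,
\end{equation}
where $\phi$ and $h$ are symmetric and measurable, and $0<\alpha\le1$. The inverse temperature is included in $\Phi$. Translation invariance is not assumed. We always suppose that, for some $0<h_0\le h_1$ and $0<r_0\le r_1$,
\begin{equation}\label{eq:h}
h_0\,\1_{\{|x-y|\le r_0\}}\le h(x,y)\le h_1\,\1_{\{|x-y|\le r_1\}} .
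\end{equation}
We choose the unit of length so that $r_0=2\sqrt d$.

\begin{defi}\label{def:adm}
Let $0<\sigma\le1$. The potential \eqref{eq:pot} has \emph{core at most $\sigma$} if one of the following holds.
\begin{enumerate}
\item[(A)] \emph{Repulsive case.} $\alpha=1$, $\phi$ takes values in $[0,+\infty]$, and $\phi(x,y)=0$ for $|x-y|>\sigma$. The choice $\phi\equiv0$ is allowed.
\item[(B)] \emph{Hard-core case.} There are $\sigma_0>0$ and $\phi_1<\infty$ such that $\phi\ge-\phi_1$, $\phi(x,y)=+\infty$ for $|x-y|<\sigma_0$, and $|\phi(x,y)|\le\phi_1\1_{\{|x-y|\le r_1\}}$ for $|x-y|>\sigma$.
\end{enumerate}
\end{defi}

For a bounded $\Delta\subset\R^d$ and a fugacity $z>0$, let $\mu_\Delta$ be the probability measure whose density with respect to the Poisson process of intensity $z\,dx\,du$ on $\Delta\times G$ is proportional to $\exp(-\sum_{\text{pairs}}\Phi)$. Gibbs measures are defined by the DLR equations, as in \cite{FGS}.

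The \emph{cell} $c\in\Z^d$ is the cube $c+[0,1)^d$. By \eqref{eq:h}, $h\ge h_0$ for two particles in equal or adjacent cells. We write $S_c$ for the sum of $Q(u)$ over the particles of the cell $c$, and $Q_c$ for the corresponding average, with $Q_c=0$ if the cell is empty.

\subsection{Boxes and rare sets}

For $k\ge1$ let $\Lambda_k=\{0,\dots,k!-1\}^d$, with its nearest-neighbor edges. A \emph{$k$-box} is a translate of $\Lambda_k$ by a vector of $k!\,\Z^d$. Thus $1$-boxes are sites, and for $k\ge2$ a $k$-box is a grid of $k^d$ boxes of level $k-1$, called its \emph{children}. Two $k$-boxes are \emph{adjacent} if they share a face.

\begin{defi}
A random set $\mathcal B$ is \emph{$q$-rare} if $P(S\subseteq\mathcal B)\le q^{|S|}$ for every finite set $S$.
\end{defi}

\begin{obs}\label{obs:rare}
Two operations preserve rarity, with a new parameter that tends to $0$ with $q$.
\begin{enumerate}
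\item[i.] The union of two $q$-rare sets is $4\sqrt q$-rare, since one of them must contain half of $S$.
\item[ii.] Let $(V_x)$ be sets of at most $m$ elements, each element lying in at most $m$ of them. If $\mathcal B$ is $q$-rare, then $\{x:V_x\cap\mathcal B\ne\emptyset\}$ is $(mq)^{1/m^2}$-rare, since every $S$ contains at least $|S|/m^2$ points with disjoint $V_x$.
\end{enumerate}
\end{obs}

\section{Main results}

\begin{teo}[Orientational order in continuum gases]\label{teo:gas}
Consider the polar or the nematic case, and let $0<\epsilon\le\frac12$. There exists $\sigma=\sigma(d,N,\alpha,h_0,r_1,\epsilon)>0$ with the following property. If $\Phi$ has core at most $\sigma$, there is $z_0<\infty$ such that for all $z\ge z_0$:
\begin{itemize}
\item[(a)] For every $K\ge2$ and all distinct cells $c,c'$ of $\Delta=[0,K!)^d$,
$$\mu_\Delta\bigl(Q_c\cdot Q_{c'}\bigr)\ge1-\epsilon .$$
\item[(b)] There is more than one Gibbs measure.
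\item[(c)] If $\Phi$ is translation invariant, there are $s>0$ and translation-invariant Gibbs measures $(\mu^e)_{e\in G}$ with $\mu^e(S_0)=s\,Q(e)$.
\end{itemize}
The threshold $z_0$ depends on $\Phi$ only through $\alpha,h_0,h_1,r_1$ and, in case (B), $\sigma_0$ and $\phi_1$.
\end{teo}

The same proof gives a result for spins at fixed positions. For a finite $\Lambda\subset\Z^d$ and couplings $J_{xy}\ge0$ between \emph{arbitrary} pairs of sites, let $\langle\cdot\rangle_{\Lambda,J}$ denote expectation on $G^\Lambda$ with weight $\exp(-\sum J_{xy}U(u_x,u_y))$.

\begin{teo}[Lattice models without reflection positivity]\label{teo:lattice}
Consider the polar or the nematic case.
\begin{itemize}
\item[(a)] For every $\epsilon>0$ there is $\beta_0$ such that, if $J_{xy}\ge\beta_0$ for all nearest neighbors, then
$$\langle Q(u_x)\cdot Q(u_y)\rangle_{\Lambda_K,J}\ge1-\epsilon\qquad\text{for all }K\ge2\text{ and }x,y\in\Lambda_K .$$
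\item[(b)] Consider bond percolation on $\Z^d$ with parameter $p>p_c$. There are $\beta_0$ and $n$ such that, if $J\ge0$ is a function of the percolation configuration with $J_{xy}\ge\beta_0$ on the open edges, then for $\Lambda=\{0,\dots,nK!-1\}^d$ and all $K\ge2$
$$E\,\Bigl\langle\Bigl|\frac1{|\Lambda|}\sum_{x\in\Lambda}Q(u_x)\Bigr|^2\Bigr\rangle_{\Lambda,J}\ge\frac1{2n^{2d}} .$$
\end{itemize}
\end{teo}

Both theorems are deduced in Section \ref{sec:proofs} from a general criterion, Theorem \ref{teo:frame}.

\section{Applications}

In this section lengths are measured in arbitrary units. Each statement follows from Theorem \ref{teo:gas} after rescaling.

\subsection{The Widom--Rowlinson model with a continuum of species}

\begin{cor}
Let $\beta,r>0$ and $\Phi=\beta\1_{\{|x-y|\le r\}}U(u,v)$, and let $v_r$ be the volume of the ball of radius $r$. The Gibbs measure is unique if $zv_r<1$. For all large $z$ there is a continuum of translation-invariant Gibbs measures which are not $O(N)$-invariant.
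\end{cor}

\begin{proof}
The diluteness coefficient of \cite[Definition 3.1]{FGS}, for a constant size function, is $zv_r$. When it is less than one, \cite[Theorem 3.2]{FGS} gives uniqueness. The second assertion is case (A) of Theorem \ref{teo:gas} with $\phi\equiv0$.
\end{proof}

This includes \eqref{eq:example}. In case (A) the threshold $z_0$ does not depend on $\phi$, and the density is at most $z$. Adding a small hard core therefore gives ordered gases of hard spheres with arbitrarily small packing fraction.

\subsection{Heisenberg and Maier--Saupe fluids}

Consider hard spheres of diameter $\sigma_0$ which interact outside the core through one of the potentials
$$-\beta J(x-y)\,u\cdot v,\qquad-\beta J(x-y)\,\bigl(\tfrac32(u\cdot v)^2-\tfrac12\bigr),\qquad\beta J(x-y)\,|u\times v| ,$$
with $u,v\in S^2$. Here $J\ge0$ is even, bounded, compactly supported and bounded away from zero near the origin. The first two are the Heisenberg and Maier--Saupe fluids. The third has Onsager's angular dependence, and corresponds to $\alpha=\frac12$. All three fall under case (B). Hence, for every $\beta>0$ and every sufficiently small $\sigma_0$, they break the $O(3)$ symmetry at all large fugacities.

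\subsection{Discretizations}

Let $x_\varepsilon=\varepsilon\lfloor x/\varepsilon\rfloor$, coordinatewise. Given $\Phi$, set $\Phi^\varepsilon((x,u),(y,v))=\Phi((x_\varepsilon,u),(y_\varepsilon,v))$. If desired, replace this value by $+\infty$ when $x_\varepsilon=y_\varepsilon$. The map $x\mapsto x_\varepsilon$ turns the gas with potential $\Phi^\varepsilon$ into the gas on $\varepsilon\Z^d$ with fugacity $z\varepsilon^d$ per site. This is the spatial discretization of \cite{FGS}.

\begin{cor}
If the core of $\Phi$ is sufficiently small, there are $z_0$ and $\varepsilon_0>0$ such that conclusions (a) and (b) of Theorem \ref{teo:gas} hold for $\Phi^\varepsilon$, with cells of a fixed size, for all $z\ge z_0$ and all $\varepsilon\le\varepsilon_0$.
\end{cor}

\begin{proof}
For small $\varepsilon$, all the $\Phi^\varepsilon$ satisfy \eqref{eq:h} and Definition \ref{def:adm} with $r_0,r_1,\sigma_0,\sigma$ replaced by $r_0/2,2r_1,\sigma_0/2,2\sigma$.
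\end{proof}

\section{Networks of Brownian cables}

\subsection{Networks}

Let $p^S_t(u,v)$ be the transition density, with respect to $du$, of Brownian motion on the sphere. Its eigenvalue on spherical harmonics of degree $l$ is $e^{-tl(l+N-2)/2}$. Put $p_t=p_t^S$ in the polar case, and $p_t(u,v)=\frac12(p^S_t(u,v)+p^S_t(u,-v))$ in the nematic case. With $\nu=(N-1)/2$, the Gaussian bounds on compact manifolds \cite{LY} read
\begin{equation}\label{eq:heat}
C^{-1}t^{-\nu}e^{-C\dist(u,v)^2/t}\le p_t(u,v)\le Ct^{-\nu}e^{-\dist(u,v)^2/(Ct)},\qquad 0<t\le1 .
\end{equation}

\begin{defi}
A \emph{network} is a finite multigraph $(V,E)$ without loops, whose edges, called \emph{bonds}, carry times $t_e\in(0,\infty)$. Its spins have law proportional to
$$\prod_{e=xy\in E}p_{t_e}(u_x,u_y)\prod_{x\in V}du_x .$$
Given the spins, each bond carries an independent \emph{cable}. This is a Brownian motion of duration $t_e$ started at $u_x$ and conditioned to end at $u_y$ (polar case) or in $\{u_y,-u_y\}$ (nematic case).

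In a \emph{mixed network} each bond has a probability measure $\pi_e$ instead of a time, and times and spins have joint law proportional to $\prod_ep_{t_e}(u_x,u_y)\pi_e(dt_e)\prod_xdu_x$. We write $Z$ for the normalizing constant and $\langle\cdot\rangle$ for the expectation.
\end{defi}

The next lemma shows that, given the positions, the spins of the gas form a mixed network.

\begin{lema}\label{lema:mix}
For each $\lambda>0$ there is a probability measure $\pi^\lambda$ on $(0,\infty)$ such that $e^{-\lambda U^\alpha}$ is a constant multiple of $\int p_t\,\pi^\lambda(dt)$. For every $\tau>0$, the number $\pi^\lambda((0,\tau])$ is positive and tends to $1$ as $\lambda\to\infty$.
\end{lema}

\begin{proof}
Hartman and Watson \cite{HW} proved that, for every $b>0$ and $N\ge2$, the kernel $e^{b\,u\cdot v}$ is a constant multiple of a mixture of the $p_t^S$. Symmetrizing, $\cosh(b\,u\cdot v)$ is a multiple of a mixture of the nematic kernels. Since $e^{\lambda(u\cdot v)^2}=E\cosh(\sqrt{2\lambda}\,X\,u\cdot v)$ for a standard normal $X$, this settles $\alpha=1$. For $\alpha<1$, the function $s\mapsto e^{-\lambda s^\alpha}$ is the Laplace transform of a probability measure on $(0,\infty)$.

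The eigenvalue of $e^{b\,u\cdot v}$ in degree $l$ is proportional to $I_{l+N/2-1}(b)\ge(b/2)^{l+N/2-1}/\Gamma(l+N/2)$, which decays more slowly than $e^{-\tau l^2/2}$. So none of the Hartman--Watson mixing measures is carried by $(\tau,\infty)$, and neither is $\pi^\lambda$. As $\lambda\to\infty$ the normalized kernel concentrates on $\{\dist=0\}$. Hence its eigenvalue in degree two, $\int e^{-Nt}\pi^\lambda(dt)$, tends to $1$.
\end{proof}

\subsection{The abelian model in a coordinate plane}

A \emph{plane} is an ordered pair $\Pi=(i,j)$ of distinct indices in $\{1,\dots,N\}$. Given $\Pi$, we write
$$u^i+\ii u^j=re^{\ii\theta},\qquad\zeta=e^{2\ii\theta},$$
adding a superscript $\Pi$ when needed. Both $r$ and $\zeta$ are even functions of $u$. Let $\mathcal R^\Pi$ be the $\sigma$-algebra generated by the absolute values $|u^m|$, $m\ne i,j$, at all vertices and along all cables. Almost surely no cable meets $\{r=0\}$, which has codimension two. So the integral along the cable
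$$T_e=\int_0^{t_e}r(s)^{-2}\,ds$$
is finite and $\mathcal R^\Pi$-measurable. Let $\T=\R/2\pi\Z$, and let $\mathsf n_T$ be the density on $\T$ of a centered normal variable of variance $T$. Fix an orientation of each bond.

\begin{lema}\label{lema:abel}
Consider a network and condition on $\mathcal R^\Pi$. There are a compact abelian group $\mathbb G$ and continuous homomorphisms $\theta_x,a_e:\mathbb G\to\T$, with
\begin{equation}\label{eq:flat}
2a_e=2(\theta_y-\theta_x)\qquad\text{for each bond }e=xy,
\end{equation}
such that the angles are distributed as $(\theta_x(g))_{x\in V}$, where $g$ has density proportional to $\prod_e\mathsf n_{T_e}(a_e(g))$ with respect to Haar measure.
\end{lema}

\begin{proof}
The group $A=\T\times\{\pm1\}^{N-2}$, written additively, acts on the sphere by rotating the plane $\Pi$ and changing the signs of the other coordinates. A spin is described by its orbit $(|u^m|)_{m\ne i,j}$ and an element of $A$. Under $du$ these are independent, and the latter is uniform.

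The Laplacian of the sphere is the sum of $r^{-2}\partial_\theta^2$ and an operator in the coordinates $(u^m)_{m\ne i,j}$. Hence, given the path of these coordinates, the increment of $\theta$ along a Brownian motion is centered normal with variance $\int r^{-2}$. By the reflection principle, given the path of the orbit, the coordinates which have vanished at some time end with independent uniform signs. The others keep their signs. The law of the path of the orbit depends only on the initial orbit.

So, given the path of the orbit along $e$, the increment in $A$ is the sum of a normal angle of variance $T_e$ and an independent uniform element of a subgroup $H_e$ of sign changes. In the nematic case, averaging over the endpoints $\pm u_y$ amounts to adjoining to $H_e$ the antipodal map $(\pi,-1,\dots,-1)$. In either case $H_e\subseteq\{0,\pi\}\times\{\pm1\}^{N-2}$. Given $\mathcal R^\Pi$, the elements $g_x=(\theta_x,\sigma_x)\in A$ therefore have density proportional to
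$$\prod_{e=xy}\ \sum_{(\vartheta_e,\sigma_e)\in H_e}\mathsf n_{T_e}(\theta_y-\theta_x-\vartheta_e)\,\1_{\{\sigma_x\sigma_y=\sigma_e\}} .$$
Let $\mathbb G$ be the subgroup of $A^V\times\prod_eH_e$ on which all the indicators equal one, and let $a_e=\theta_y-\theta_x-\vartheta_e$.
\end{proof}

The Haar integral of a character of $\mathbb G$ is $0$ or $1$. Consequently, for functions $F,F'$ on $\T^E$ with absolutely convergent Fourier series,
\begin{equation}\label{eq:comp}
|\widehat F|\le\widehat{F'}\qquad\Longrightarrow\qquad\Bigl|\int F(a(g))\,dg\Bigr|\le\int F'(a(g))\,dg .
\end{equation}
Since $\widehat{\mathsf n}_T>0$, the same fact shows that every character of $\mathbb G$ has nonnegative expectation under the law in Lemma \ref{lema:abel}.

\begin{lema}\label{lema:mono}
The following hold in every mixed network.
\begin{enumerate}
\item[i.] For $x\ne y$, the function $t\mapsto\langle p_t(u_x,u_y)\rangle$ is nonincreasing and at least $1$. In particular, adding a bond does not decrease $Z$. Moreover $\langle Q(u_x)\cdot Q(u_y)\rangle\ge0$.
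\item[ii.] Given the times of all other bonds, $t_e\le\tau$ with probability at least $\pi_e((0,\tau])$.
\item[iii.] Given the times, the set of bonds with $t_e\le\tau$ whose cable has diameter larger than $\delta$ is $q(\tau,\delta)$-rare, where $q(\tau,\delta)\to0$ as $\tau\to0$, for each $\delta>0$.
\item[iv.] Let $R$ be a rotation of a coordinate plane. Replacing $u_x$ by $Ru_x$ in the kernels of some of the bonds at $x$ does not increase $Z$.
\end{enumerate}
\end{lema}

\begin{proof}
(i) We have $p_t=1+\sum_{l\ge1}e^{-tl(l+N-2)/2}Y_l$, where $Y_l(u,v)$ is the reproducing kernel of the harmonics of degree $l$. Only even $l$ occur in the nematic case. Let $f_l(u)=(u^1+\ii u^2)^l$. By Schur's lemma, $Y_l(u,v)$ is a positive multiple of the average of $f_l(Ou)\overline{f_l(Ov)}$ over $O\in O(N)$. The network is $O(N)$-invariant, so $\langle Y_l(u_x,u_y)\rangle$ is a positive multiple of $\langle r_x^lr_y^le^{\ii l(\theta_x-\theta_y)}\rangle$. This is nonnegative by Lemma \ref{lema:abel}. Finally, $Q(u)\cdot Q(v)$ is a positive multiple of $Y_1$ or $Y_2$.

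(ii) The conditional law is proportional to $\langle p_t(u_x,u_y)\rangle\,\pi_e(dt)$, the expectation being taken in the network without $e$. By (i), its density with respect to $\pi_e$ is nonincreasing.

(iii) If a cable has diameter larger than $\delta$, then one of its two halves moves more than $\delta/4$ away from the corresponding end of the cable. Brownian motion does so within time $t/2$ with probability at most $Ce^{-\delta^2/(Ct)}$. By the Markov property and \eqref{eq:heat}, for all $u,v$ and $t\le\tau\le1$,
$$p_t(u,v)\,P(\text{diameter}>\delta\mid u,v)\le Ct^{-\nu}e^{-\delta^2/(Ct)} .$$
Let $q(\tau,\delta)$ be the supremum of the right-hand side over $t\le\tau$. The probability that all bonds of a set $S$ have such cables is then at most $q(\tau,\delta)^{|S|}Z_{E\setminus S}/Z_E$. The last ratio is at most $1$ by (i).

(iv) Fix the times and $\mathcal R^\Pi$. The replacement shifts the arguments of some factors $\mathsf n_{T_e}$, which does not alter the modulus of the Fourier coefficients. Apply \eqref{eq:comp} and integrate.
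\end{proof}

\subsection{A Gaussian bound on twists}

A \emph{trail} is a walk in the network that repeats no bond. For a set of bonds $\gamma$ put $T(\gamma)=\sum_{e\in\gamma}T_e$. In the following estimate nothing is assumed about the bonds outside the sets $E_m$.

\begin{prop}\label{prop:key}
Consider a network and condition on $\mathcal R^\Pi$. Let $E_1,\dots,E_n$ be disjoint sets of bonds and let $x_m,y_m$ be vertices, all of which may depend on the conditioning. Suppose that for each $m$ there is a random trail from $x_m$ to $y_m$ in $E_m$, two independent copies $\gamma,\gamma'$ of which satisfy
\begin{equation}\label{eq:overlap}
\mathbf E\,e^{4T(\gamma\cap\gamma')}\le\tfrac{17}{16}.
\end{equation}
Then, for all $\lambda_1,\dots,\lambda_n\in[0,\frac12]$,
$$E\Bigl[\exp\Bigl(\sum_m\lambda_m\im(\bar\zeta_{x_m}\zeta_{y_m})\Bigr)\Bigm|\mathcal R^\Pi\Bigr]\le\exp\Bigl(3\sum_m\lambda_m^2\Bigr).$$
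\end{prop}

\begin{proof}
Fix $m$ for the moment. For $b\in\R^{E_m}$ let $\gamma\cdot b$ be the sum of $\pm b_e$ along $\gamma$, with signs given by the orientations. Define
$$W(b)=\mathbf E\exp\bigl(4\ii\,\gamma\cdot b+2T(\gamma)\bigr),\qquad\psi(b)=\im\sgn W(b),$$
where $\sgn w=w/|w|$ and $\sgn0=0$. The function $\psi$ is odd, $2\pi$-periodic and bounded by $1$.

Let $X,X'\in\R^{E_m}$ have independent centered normal coordinates of variances $T_e/2$. Then $X+X'$ and $Y=X-X'$ are independent, with variances $T_e$. A Gaussian computation and \eqref{eq:overlap} give
$$E\,W(Y/2)=1,\qquad E\,|W(Y/2)|^2\le\mathbf E\,e^{4T(\gamma\cap\gamma')}\le\tfrac{17}{16}.$$
The number $\kappa=E\sgn W(Y/2)$ is real, by the symmetry of $Y$. Since $|\sgn w-1|\le2|w-1|$, we have $\kappa\ge\frac12$.

Let $f$ be the density of $X$ on $\T^{E_m}$, so that $f*f=\prod_{e\in E_m}\mathsf n_{T_e}$. Take $g\in\mathbb G$ and $s\in\R^{E_m}$ with $s_e\equiv a_e(g)$ modulo $2\pi$. By \eqref{eq:flat}, $e^{2\ii\gamma\cdot s}=\bar\zeta_{x_m}\zeta_{y_m}$ for every trail $\gamma$ from $x_m$ to $y_m$. Therefore $W((s+Y)/2)=\bar\zeta_{x_m}\zeta_{y_m}W(Y/2)$. Conditioning on $X+X'=s$, we obtain
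\begin{equation}\label{eq:conv}
\bigl((f\psi)*f\bigr)(a(g))=\kappa\,\im(\bar\zeta_{x_m}\zeta_{y_m})\,(f*f)(a(g)).
\end{equation}

Now define on $\T^{E_m}$
$$F_m=f*f+\frac{\lambda_m}\kappa\,(f\psi)*f,\qquad F_m'=f*f-\frac{\lambda_m^2}{2\kappa^2}\,(f\psi)*(f\psi).$$
These are sums of convolutions of bounded functions, so their Fourier series converge absolutely. We have $\hat f>0$. Since $f\psi$ is real and odd, $\widehat{f\psi}=\ii\chi$ with $\chi$ real. Hence
$$|\widehat{F_m}|=\hat f\,\Bigl(\hat f^2+\frac{\lambda_m^2}{\kappa^2}\chi^2\Bigr)^{1/2}\le\hat f^2+\frac{\lambda_m^2}{2\kappa^2}\chi^2=\widehat{F_m'} .$$
On the other hand, $|F_m'|\le(1+2\lambda_m^2)\,f*f$ pointwise.

The sets $E_m$ are disjoint. We may thus apply \eqref{eq:comp} to $\prod_mF_m$ and $\prod_mF_m'$, each multiplied by the factors $\mathsf n_{T_e}$ of the remaining bonds. In view of \eqref{eq:conv}, this gives
$$E\Bigl[\prod_m\bigl(1+\lambda_m\im(\bar\zeta_{x_m}\zeta_{y_m})\bigr)\Bigm|\mathcal R^\Pi\Bigr]\le\prod_m(1+2\lambda_m^2).$$
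To finish, use $e^s\le(1+s)e^{s^2}$ for $|s|\le\frac12$.
\end{proof}

\section{A criterion for long-range order}

We now show that a network orders as soon as it contains a slightly damaged copy of the lattice made of bonds with short times.

\begin{defi}
An \emph{$(L,\tau)$-frame} over $\Lambda_K$ in a network consists of:
\begin{enumerate}
\item[$\bullet$] distinct vertices $v(c)$, for some of the sites $c\in\Lambda_K$;
\item[$\bullet$] \emph{links}, for some of the edges $cc'$ of $\Lambda_K$. A link is a trail from $v(c)$ to $v(c')$ with at most $L$ bonds, each of time at most $\tau$. Different links have no bond in common.
\end{enumerate}
A site is \emph{defective} if it has no vertex, or if some edge of $\Lambda_K$ at it has no link. We write $u_c$ and $\zeta_c$ for $u_{v(c)}$ and $\zeta_{v(c)}$.
\end{defi}

\begin{teo}\label{teo:frame}
For all $L\ge1$ and $\eta>0$ there exist $q,\tau>0$, depending also on $d$ and $N$, with the following property. Let $K\ge2$. Consider a random network with a random $(L,\tau)$-frame over $\Lambda_K$ and, given both, sample the spins of the network. If the set of defective sites is $q$-rare, then for all $c,c'\in\Lambda_K$
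$$P\bigl(c,c'\text{ are not defective and }\dist(u_c,u_{c'})\le\eta\bigr)\ge1-\eta .$$
\end{teo}

The proof occupies the rest of this section. Constants $C$ depend only on $d$ and $N$.

\subsection{Random paths in good boxes}

Suppose that some sites have been declared \emph{open}. A $1$-box is \emph{good} if it is open. For $k\ge2$, a $k$-box is good if at most one of its children is not good. For a good box $B$, let $m_B$ be the law of the site obtained by choosing uniformly a good child of $B$, then a good child of that child, and so on.

\begin{lema}\label{lema:paths}
There is $s_0=s_0(d)>0$ such that the following holds. Let $k\ge13$ and let $B,B'$ be adjacent good $(k-1)$-boxes. There is a random triple $(c,c',\mathcal T)$, with $(c,c')$ of law $m_B\otimes m_{B'}$ and $\mathcal T\subseteq B\cup B'$, such that:
\begin{enumerate}
\item[i.] Two independent copies of $\mathcal T$ intersect with probability at most $Ck^{-11}$.
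\item[ii.] For each value of the triple there is a random self-avoiding path of open sites from $c$ to $c'$ in $\mathcal T$, such that the number $I$ of common sites of two independent copies satisfies $\mathbf Ee^{sI}\le e^{Cs}$ for $0\le s\le s_0$.
\end{enumerate}
\end{lema}

\begin{proof}
We construct self-avoiding paths $\Gamma_j$ of adjacent good $j$-boxes, for $j=k-1,\dots,1$, starting from $\Gamma_{k-1}=(B,B')$. Given $\Gamma_j$ with $j\ge2$, make the following independent uniform choices.
\begin{enumerate}
\item[$\bullet$] For each two consecutive boxes, choose a \emph{door}: a pair of adjacent good children, one on each side of the common face. There are at least $j^{d-1}-2\ge\frac12j^{d-1}$ possibilities.
\item[$\bullet$] In the first and in the last box, choose a good child as \emph{terminal}.
\item[$\bullet$] In each box, choose a good child as \emph{hub}.
\end{enumerate}
In each box, the doors and terminals single out two children. Join each of them to the hub by $d$ straight segments, correcting one coordinate at a time in a predetermined order. For a door, begin with the coordinate normal to the face. If the resulting route meets a child that is not good, go around it through the children of the box at $\ell^\infty$-distance one from it. Erase loops inside each box. Concatenating the routes gives $\Gamma_{j-1}$.

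The route in a box has length at most $Cj$. A given child can lie on a given segment only if $d-1$ coordinates, taken from the hub and from the door or terminal, have prescribed values. This has probability at most $4j^{1-d}$. A detour occurs only if the child that is not good is hit. So
\begin{equation}\label{eq:hit}
\text{each child is visited with conditional probability at most }Cj^{1-d}.
\end{equation}
Let $c,c'$ be the ends of $\Gamma_1$, and let $\mathcal T$ be the union of the boxes of $\Gamma_{k-12}$. The ends are determined by the choices of terminals, and have the required law.

(i) Let $I_j$ be the number of common boxes of two independent copies of $\Gamma_j$. By \eqref{eq:hit} and $d\ge3$,
$$\mathbf EI_{j-1}\le Cj^{2-d}\,\mathbf EI_j\le\frac Cj\,\mathbf EI_j .$$
Since $I_{k-1}=2$, eleven steps give $\mathbf EI_{k-12}\le Ck^{-11}$.

(ii) Now fix $\Gamma_{k-12}$ and all the terminals, and continue the construction twice, independently. Define $I_j$ as before. Condition on both copies of $\Gamma_j$ and on the first copy of $\Gamma_{j-1}$. Then $I_{j-1}=\sum_b\xi_b$, where $b$ runs over the $I_j$ common boxes and $0\le\xi_b\le Cj$ counts the common children in $b$. Except in the two end boxes, \eqref{eq:hit} gives $\mathbf E\xi_b\le C/j$. The $\xi_b$ at even positions of the second path are independent, and so are those at odd positions. By the Cauchy--Schwarz inequality, and since $e^x\le1+2x$ on $[0,1]$, there is $C_*$ such that
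$$\mathbf Ee^{sI_{j-1}}\le e^{C_*js}\,\mathbf Ee^{(C_*s/j)I_j}\qquad\text{whenever }C_*js\le1 .$$
Put $s_j=sC_*^{j-1}/j!$. If $s_0$ is small, then $C_*js_{j-1}\le1$ for all $j\ge2$. Iterating, and using $I_{k-12}\le2(Ck)^{11}$, we get
$$\log\mathbf Ee^{sI_1}\le\sum_{j\ge2}C_*js_{j-1}+2(Ck)^{11}s_{k-12}\le Cs .\qedhere$$
\end{proof}

\subsection{Twisted boxes}

Set $\rho=\frac12N^{-1/2}$. Given a plane $\Pi$, call a site \emph{$\Pi$-open} if it is not defective and $r^\Pi\ge\rho$ along all the cables of its links. This defines \emph{$\Pi$-good} boxes and measures $m_B^\Pi$. Given the network and the frame, they are determined by $\mathcal R^\Pi$. For a $\Pi$-good box put
$$M_B^\Pi=\sum_cm_B^\Pi(c)\,\zeta_c^\Pi .$$
This is the average of $M^\Pi$ over the $\Pi$-good children of $B$.

\begin{defi}
A $k$-box is \emph{twisted} if, for some plane $\Pi$, it has adjacent $\Pi$-good children $B,B'$ with $\im\bigl(\overline{M_B^\Pi}M_{B'}^\Pi\bigr)>k^{-3}$.
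\end{defi}

\begin{lema}\label{lema:twist}
There are $b>0$ and $k_1$, depending only on $d$ and $N$, such that the following holds if $L\tau$ is small enough. Disjoint boxes of levels $k(1),\dots,k(n)\ge k_1$ are all twisted with probability at most $\prod_le^{-bk(l)}$.
\end{lema}

\begin{proof}
Fix the network, the frame, a plane $\Pi$, and an ordered pair $B_l,B_l'$ of adjacent children in each box. Condition on $\mathcal R^\Pi$, and suppose that all these children are $\Pi$-good.

In the $l$-th box, of level $k=k(l)$, sample $k^7$ independent triples $(c,c',\mathcal T)$ from Lemma \ref{lema:paths}, independently of the spins. Keep those whose set $\mathcal T$ meets none of the others. To each kept triple associate the bonds of the links having both ends in $\mathcal T$. These sets of bonds are disjoint, within a box and between boxes. A link at a $\Pi$-open site has $T\le L\tau/\rho^2$. So for small $L\tau$, Lemma \ref{lema:paths}(ii) provides trails satisfying \eqref{eq:overlap}.

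Apply Proposition \ref{prop:key} with $\lambda=k^{-3}/12$ for the kept triples of a $k$-box. Then average over the sampling, using Jensen's inequality. A given triple is discarded with probability at most $Ck^{-4}$, so
$$E\Bigl[\exp\sum_l\frac{k(l)^4}{12}\Bigl(\im\bigl(\overline{M^\Pi_{B_l}}M^\Pi_{B_l'}\bigr)-Ck(l)^{-4}\Bigr)\Bigm|\mathcal R^\Pi\Bigr]\le\exp\sum_l\frac{k(l)}{48}.$$
Take $k_1\ge\max\{13,2C\}$. By Markov's inequality, the probability that all the chosen pairs are $\Pi$-good and exceed their thresholds is at most $\prod_le^{-k(l)/48}$.

If each box is assigned its own plane, group the boxes by plane. There are fewer than $N^2$ groups, and the probability of an intersection is at most the smallest of the probabilities. This gives the bound $\prod_le^{-k(l)/(48N^2)}$. Finally, a $k$-box allows at most $2dN^2k^d$ choices of a plane and a pair. Sum over these choices and enlarge $k_1$.
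\end{proof}

\subsection{Nice boxes are aligned}

Let $k_0\ge k_1$ and $\delta>0$ be parameters. A site is \emph{calm} if it is not defective and all the cables of its links have diameter at most $\delta/L$. For a calm site $c$, these cables stay within distance $\delta$ of $u_c$.

\begin{defi}
A $k_0$-box is \emph{nice} if all its sites are calm, and its \emph{bulk} is then the whole box. For $k>k_0$, a $k$-box is nice if it is not twisted and at most one of its children is not nice. Its bulk is the union of the bulks of its nice children.
\end{defi}

We shall use two elementary facts. First, two nice children of a nice $k$-box are joined by a chain of at most $Ck$ adjacent nice children. Second, the bulks of adjacent nice boxes contain adjacent sites. Indeed, above level $k_0$ at most two of the pairs of children across the common face fail to be nice, and one descends by induction.

\begin{lema}\label{lema:align}
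Let $\eta>0$. If $k_0$ is large enough, and $\delta$ is then small enough, $\dist(u_c,u_{c'})\le\eta$ for any two sites in the bulk of a nice box.
\end{lema}

\begin{proof}
The statement is deterministic. We proceed in two steps.

\emph{Step 1: one plane.} Let $|\zeta_*|=1$. Say that $(\Pi,\zeta_*)$ \emph{fits} a nice box if every site $c$ of its bulk is $\Pi$-open and has $|\zeta_c^\Pi-\zeta_*|\le\frac1{10}$. It then fits the nice children too, and by induction the box is $\Pi$-good. In the descent that defines $m_B^\Pi$, the probability of passing from a nice $j$-box, $j>k_0$, to a child that is not nice is at most $j^{-d}$. So the bulk has mass at least $1-\sum_{j>k_0}j^{-3}\ge\frac{19}{20}$, and
$$|M_B^\Pi-\zeta_*|\le\tfrac15 .$$
Let $\Theta_B$ and $\Theta_c$ be the principal arguments of $M_B^\Pi/\zeta_*$ and $\zeta_c^\Pi/\zeta_*$. Suppose that $(\Pi,\zeta_*)$ fits two adjacent nice children $B,B'$ of a $k$-box that is not twisted. The last display, together with the absence of a twist for both orders of the pair, gives
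\begin{equation}\label{eq:adj}
|\Theta_B-\Theta_{B'}|\le2k^{-3}.
\end{equation}
Now let $(\Pi,\zeta_*)$ fit a nice $k$-box $B$, with $k>k_0$. By \eqref{eq:adj} along chains, the arguments of its nice children differ by at most $Ck^{-2}$. The one remaining child changes the average $M_B^\Pi$ by at most $2k^{-d}$. Hence $|\Theta_B-\Theta_{B'}|\le Ck^{-2}$ for every nice child $B'$. At level $k_0$ all the spins lie within $d\,k_0!\,\delta$ of one another. Summing over the levels,
\begin{equation}\label{eq:bulk}
|\Theta_B-\Theta_c|\le\omega:=C_1\bigl(k_0^{-1}+k_0!\,\delta\bigr)\qquad\text{for every }c\text{ in the bulk of }B,
\end{equation}
whenever $(\Pi,\zeta_*)$ fits $B$. Here $C_1$ depends only on $d$ and $N$, and we are free to enlarge it.

\emph{Step 2: all planes.} Let $w\in G$ and choose $i$ with $|w^i|\ge2\rho$. For $\Pi=(i,j)$ we have $\zeta^\Pi=(1+\ii s_j)/(1-\ii s_j)$, where the $s_j=u^j/u^i$ form a coordinate system near $w$. So there are $\eta_0,C_0>0$, depending only on $N$, such that $\dist(u,w)\le\eta_0$ implies $r^{(i,j)}(u)\ge\rho$ for all $j\ne i$, and
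\begin{equation}\label{eq:chart}
C_0^{-1}\dist(u,w)\le\max_{j\ne i}\bigl|\zeta^{(i,j)}(u)-\zeta^{(i,j)}(w)\bigr|\le C_0\dist(u,w).
\end{equation}
We may assume $4\eta\le\eta_0$ and $3C_0\eta\le\frac1{10}$. Choose $k_0$ and then $\delta$ so that $3C_0\omega\le\eta$ and $d\,k_0!\,\delta\le\eta$. The lemma then holds at level $k_0$.

Assume it at level $k-1$. Let $c_0$ be a site in the bulk of a nice $k$-box, put $w=u_{c_0}$, and choose $i$ as above. Let $B_0,B_1,\dots$ be a chain of at most $Ck$ adjacent nice children with $c_0\in B_0$. We show by induction on $m$ that the spins of the bulk of $B_m$ lie within $\eta$ of $w$. For $m=0$ this is the hypothesis at level $k-1$.

Suppose it is known for $B_0,\dots,B_{m-1}$. The bulks of $B_{m-1}$ and $B_m$ contain adjacent calm sites. So the spins of the bulk of $B_m$ lie within $2\eta+\delta\le3\eta$ of $w$, and their cables within $4\eta$. Thus, for every $j\ne i$, the pair $((i,j),\zeta^{(i,j)}(w))$ fits each of $B_0,\dots,B_m$. For this pair $\Theta_{c_0}=0$. By \eqref{eq:adj} and \eqref{eq:bulk}, every $c$ in the bulk of $B_m$ satisfies
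$$|\Theta_c|\le|\Theta_c-\Theta_{B_m}|+|\Theta_{B_m}-\Theta_{B_0}|+|\Theta_{B_0}-\Theta_{c_0}|\le2\omega+Ck^{-2}\le3\omega .$$
Now \eqref{eq:chart} gives $\dist(u_c,w)\le3C_0\omega\le\eta$, which closes both inductions.
\end{proof}

\subsection{Proof of Theorem \ref{teo:frame}}

Take $k_0$ large, in a way that depends only on $d$, $N$ and $\eta$, and then $\delta$ as in Lemma \ref{lema:align}. By Lemma \ref{lema:mono}(iii) and Remark \ref{obs:rare}, the set of sites that are not calm is $q'$-rare, where $q'\to0$ as $q,\tau\to0$. Choose $q$ and $\tau$ so that Lemma \ref{lema:twist} applies and $(k_0!)^d\sqrt{q'}\le k_0^{-4d}$. If $K<k_0$, all sites are calm with probability at least $1-\eta$, and the theorem follows. So let $K\ge k_0$.

We define \emph{witnesses} recursively. A witness for a $k_0$-box is one of its sites. A witness for a $k$-box, $k>k_0$, is either the box itself, or a collection formed by witnesses for two distinct children. A witness thus consists of disjoint boxes and distinct sites. It \emph{occurs} if all its boxes are twisted and none of its sites is calm. A box that is not nice has a witness that occurs.

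By the Cauchy--Schwarz inequality and Lemma \ref{lema:twist}, a witness occurs with probability at most the product of a factor $e^{-bk/2}$ for each of its $k$-boxes and a factor $\sqrt{q'}$ for each of its sites. Let $f_k$ be the sum of these products over all witnesses for a $k$-box. Then
$$f_{k_0}=(k_0!)^d\sqrt{q'}\le k_0^{-4d},\qquad f_k\le e^{-bk/2}+k^{2d}f_{k-1}^2 .$$
For large $k_0$, induction gives $f_k\le k^{-4d}$ for all $k\ge k_0$.

With probability at least $1-2\sum_{k\ge k_0}k^{-4d}\ge1-\eta$, all the boxes of levels $k_0,\dots,K$ that contain $c$ or $c'$ are nice. Both sites then belong to the bulk of $\Lambda_K$, and Lemma \ref{lema:align} applies. \qed

\section{Proofs of Theorems \ref{teo:gas} and \ref{teo:lattice}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{teo:gas}}

Given the positions, we regard the spins as a mixed network in the following way. Two particles in equal or adjacent cells are joined by a \emph{basic} bond of weight $e^{-h_0U^\alpha}$. What remains of $h$, for any pair, is represented by another bond. Lemma \ref{lema:mix} applies to all these bonds. By Lemma \ref{lema:mono}(ii),
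\begin{equation}\label{eq:dom}
\begin{gathered}
\text{the set of basic bonds with }t_e\le\tau\text{ dominates an independent}\\
\text{Bernoulli set of parameter }\kappa_\tau:=\pi^{h_0}((0,\tau])>0 .
\end{gathered}
\end{equation}
To build a frame we need most cells to contain many particles. In case (A) this requires some care, since a new particle may interact with very many others. In this subsection constants may depend on the parameters listed at the end of Theorem \ref{teo:gas}, but not on $z$ or on the volume.

\subsubsection{Alignment inside a cell}

\begin{lema}\label{lema:cell}
Let $\alpha=1$. Fix the positions, and add to the mixed network any further vertices and bonds. If $x,y$ belong to a cell with $n$ particles, then $\langle U(u_x,u_y)\rangle\le C/n$.
\end{lema}

\begin{proof}
Fix a small $\delta_1>0$, and $\tau$ with $q(\tau,\delta_1/2)\le\frac14$. The particles $x\ne y$ are joined by $n-2$ disjoint chains of two basic bonds. Suppose that $m$ of these chains have both times at most $\tau$. If $\dist(u_x,u_y)>\delta_1$, each of them has a cable of diameter larger than $\delta_1/2$. By Lemma \ref{lema:mono}(iii) this has probability at most $2^m4^{-m}$. Since \eqref{eq:dom} also holds in the enlarged network, we get $P(\dist(u_x,u_y)>\delta_1)\le(1-\kappa_\tau^2/2)^{n-2}$. So the event $\mathcal A$ that all the spins of the cell lie within $\delta_1$ of one another has probability at least $1-C/n$.

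Let $V_x(u)=h_0\sum U(u,u_{x'})$, summed over the particles $x'\ne x$ of the cell. Let $R_s$ be the rotation by the angle $s$ in a coordinate plane. By Lemma \ref{lema:mono}(iv), the function $s\mapsto\langle\exp(V_x(u_x)-V_x(R_su_x))\rangle$ has a maximum at $s=0$. Therefore, at $s=0$,
$$\bigl\langle(\partial_sV_x(R_su_x))^2\bigr\rangle\le\bigl\langle\partial_s^2V_x(R_su_x)\bigr\rangle\le Cn .$$
Let $V$ be defined like $V_x$, but with the sum over all the particles of the cell. Its gradient on the sphere satisfies $\nabla V(u_x)=\nabla V_x(u_x)$. Summing over the planes gives $\langle|\nabla V(u_x)|^2\rangle\le Cn$.

The Hessian of $U(\cdot,v)$ is positive definite near $v$. Hence, on $\mathcal A$ and for small $\delta_1$, the Hessian of $V$ is at least $n/C$ along the short geodesic from $u_x$ to $u_y$ (to the nearer of $\pm u_y$ in the nematic case). Thus $n\dist(u_x,u_y)\le C(|\nabla V(u_x)|+|\nabla V(u_y)|)$ on $\mathcal A$. Square and take expectations.
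\end{proof}

\subsubsection{Occupation of the cells}

Let $n_c$ be the number of particles in the cell $c$.

\begin{lema}\label{lema:occ}
For each $M$ there is $\sigma=\sigma(d,N,r_1,M)>0$ such that the following holds if $\Phi$ has core at most $\sigma$. Under $\mu_\Delta$, the set of cells of $\Delta$ with $n_c<M$ is $q(z)$-rare, where $q(z)\to0$ as $z\to\infty$, uniformly in $\Delta=[0,K!)^d$.
\end{lema}

\begin{proof}
Call two cells \emph{near} if their distance is at most $r_1$. Let $D$ be the number of cells near a given one, itself included, and fix an integer $k>\nu D$. Consider a cell with fewer than $M$ particles. Call a tuple of at most $k$ new positions in it \emph{free} if they are at distance more than $\sigma$ from one another, from the particles of the cell, and from its boundary. Choose $\sigma$ so that the free tuples of each length always have volume at least $\frac12$.

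\emph{Case (B).} The hard core bounds the number of particles that interact with a given one. So a particle added at a free position changes the energy by at most $C$. For $n<M$, given the configuration outside $c$, we get $P(n_c=n)\le2Me^Cz^{-1}P(n_c=n+1)$. This proves the lemma in this case.

\emph{Case (A): crowded cells.} If a cell contains the spins $u_1,\dots,u_n$, H\"older's inequality gives
$$\int\prod_{l=1}^ne^{-h_0U(u,u_l)}\,du\le\int e^{-nh_0U(u,u_1)}\,du\le C_2n^{-\nu}.$$
All the other interactions are nonnegative. So, given the configuration outside $c$, we have $P(n_c=n+1)\le C_2zn^{-1-\nu}P(n_c=n)$. Put
$$\bar n=2\bigl\lceil(2C_2z)^{1/(1+\nu)}\bigr\rceil ,$$
and call $c$ \emph{crowded} if $n_c>\bar n$. The crowded cells form a $2^{-\bar n/2}$-rare set.

\emph{Case (A): insertion.} For a set of positions $\xi$ let $W(\xi)=\int\exp(-\sum hU)\prod_{x\in\xi}du_x$. Suppose that no cell near $c$ is crowded in $\xi$. We claim that for any new positions $x_1,\dots,x_k$ in $c$,
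\begin{equation}\label{eq:insert}
W(\xi\cup\{x_1,\dots,x_k\})\ge C^{-1}\,\bar n^{-\nu(k+D)}\,W(\xi).
\end{equation}
Choose one particle of $\xi$ in each nonempty cell near $c$. Enlarge the network of $\xi$ by the vertices $x_1,\dots,x_k$, \emph{without} their interactions. Join $x_1$ to $x_2,\dots,x_k$ and to the chosen particles by auxiliary bonds of time $t=1/\bar n$. Let $W'$ be the integral defining $W(\xi)$, with the new spins and the auxiliary kernels included. By Lemma \ref{lema:mono}(i), $W'\ge W(\xi)$.

By \eqref{eq:heat}, $Up_t\le Ct\,p_{C't}$ for small $t$ and a constant $C'\ge1$. The monotonicity in Lemma \ref{lema:mono}(i) then shows that $\langle U\rangle\le C/\bar n$ across each auxiliary bond. Combining this with Lemma \ref{lema:cell} and the triangle inequality, we obtain $\langle U(u_{x_l},u_y)\rangle\le C/n_{c'}$ for every particle $y$ of $\xi$ in a cell $c'$ near $c$. Let $\mathcal E$ be the sum of $hU$ over the pairs that involve a new particle. It follows that $\langle\mathcal E\rangle\le C$ in the enlarged network. There are at most $k+D$ auxiliary kernels, each bounded by $C\bar n^\nu$. So
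$$W(\xi\cup\{x_1,\dots,x_k\})\ge(C\bar n^\nu)^{-(k+D)}\,W'\,\langle e^{-\mathcal E}\rangle ,$$
and \eqref{eq:insert} follows from Jensen's inequality.

Free positions do not change $\sum\phi$, and $z\ge\bar n^{1+\nu}/C$ for large $z$. Condition on the positions outside $c$, and suppose that no other cell near $c$ is crowded. Integrating \eqref{eq:insert} over free tuples gives, for $n<M$,
$$P(n_c=n)\le C\,\bar n^{-(k-\nu D)}P(n_c=n+k)\le C\,\bar n^{-(k-\nu D)} .$$
Let $\mathcal B$ be the set of cells $c$ with $n_c<M$ and no crowded cell near $c$. If $c'$ is not near $c$, the event $c'\in\mathcal B$ is determined by the positions outside $c$. Every set $S$ contains at least $|S|/D$ cells no two of which are near. Hence $\mathcal B$ is $(C\bar n^{-(k-\nu D)})^{1/D}$-rare. A cell with $n_c<M$ belongs to $\mathcal B$ or is near a crowded cell, so Remark \ref{obs:rare} finishes the proof.
\end{proof}

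\subsubsection{Construction of the frame}

Take $q,\tau$ from Theorem \ref{teo:frame}, with $L=2$ and $\eta=\epsilon/4$. Let $M=dm+1$, with $m$ to be chosen. In each nonempty cell $c$ pick a particle $v(c)$ uniformly, independently of times and spins. If $n_c\ge M$, also pick $d$ disjoint groups of $m$ further particles, one for each coordinate direction, again without looking at times or spins.

Consider an edge from $c$ to $c'$ in the $l$-th positive direction, with $n_c,n_{c'}\ge M$. Its candidate links are the $m$ chains of two basic bonds from $v(c)$ to $v(c')$ through a particle of the $l$-th group of $c$. No bond belongs to two candidates. Take as link the first candidate with both times at most $\tau$, if there is one. By \eqref{eq:dom}, the edges of this kind left without a link form a $(1-\kappa_\tau^2)^m$-rare set.

Choose $m$ large, then $\sigma$ from Lemma \ref{lema:occ}, and then $z_0$ large. By Remark \ref{obs:rare}, the defective sites are $q$-rare for all $z\ge z_0$. For $c\ne c'$, the quantity $Q_c\cdot Q_{c'}$ is the average of $Q(u_c)\cdot Q(u_{c'})$ over the choices of $v(c)$ and $v(c')$, with the value $0$ if a cell is empty. Theorem \ref{teo:frame} gives
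$$\mu_\Delta(Q_c\cdot Q_{c'})\ge(1-\eta)(1-2\eta^2)-\eta\ge1-\epsilon .$$
This proves (a). The same proof applies to all translates of $\Delta$ by vectors of $\Z^d$.

\subsubsection{Infinite volume}

In both cases (A) and (B), the energy of adding a particle is bounded below. So on each bounded region the densities of the measures $\mu_\Delta$ with respect to the Poisson process are bounded by $C^{1+n}$, where $n$ is the number of particles in the region and $C$ does not depend on $\Delta$. Therefore these measures, and averages of their translates, have subsequences along which all bounded local observables converge. The same bound shows that the observables $S_c\cdot S_{c'}$ converge too. Since the range is finite, the limits considered below are Gibbs measures. We use the standard facts that a unique Gibbs measure is tail trivial, and that conditioning a Gibbs measure on a tail event gives a Gibbs measure \cite[Chapter 7]{Ge}.

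For (b), let $\mu$ be a limit along translated boxes that exhaust $\R^d$. It is $O(N)$-invariant, so $\mu(Q_0)=0$, whereas $\mu(Q_0\cdot Q_c)\ge\frac12$ for all $c\ne0$. Thus $\mu$ is not tail trivial.

For (c), let $\mu$ be a limit of the averages of the translates of $\mu_{[0,K!)^d}$ by the vectors of $-\Lambda_K$. It is a $\Z^d$-invariant Gibbs measure. Given the positions, Lemma \ref{lema:mono}(i) gives $\langle S_c\cdot S_{c'}\rangle\ge\langle Q_c\cdot Q_{c'}\rangle$. So $\mu(S_0\cdot S_c)\ge\frac12$ for $c\ne0$. By the ergodic theorem, the spatial averages of $S_c$ converge in $L^2$ to an invariant, tail-measurable variable $\bar S$ with $\mu(|\bar S|^2)\ge\frac12$.

The values of $\bar S$ lie in the linear span of $Q(G)$, and $\int Q\,du=0$. Hence there is $e\in G$ such that the event $\{Q(e)\cdot\bar S>0\}$ has positive probability. Condition $\mu$ on this event. Then average over the stabilizer of $e$ in $O(N)$, and over translations by $[0,1)^d$. The result is a translation-invariant Gibbs measure $\mu^e$ with $Q(e)\cdot\mu^e(S_0)>0$. As $\mu^e(S_0)$ is invariant under the stabilizer, it is a positive multiple of $Q(e)$. Rotating the spins gives the measures for all other $e$. \qed

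\subsection{Proof of Theorem \ref{teo:lattice}}

(a) On each nearest-neighbor edge, split off a bond of weight $e^{-\beta_0U}$. Take $v(c)=c$, and use this bond as a link if its time is at most $\tau$. By Lemma \ref{lema:mono}(ii), the edges without a link form a $\pi^{\beta_0}((\tau,\infty))$-rare set. By Lemma \ref{lema:mix} and Remark \ref{obs:rare}, Theorem \ref{teo:frame} applies with $L=1$ and $\eta=\epsilon/4$ once $\beta_0$ is large.

(b) Call a cube of side $n$ \emph{regular} if the percolation configuration restricted to it has a cluster joining each pair of opposite faces, and no other cluster of diameter at least $n/10$. For $p>p_c$ the probability of being regular tends to $1$ as $n\to\infty$; see \cite{Pi} and \cite[Section 7.4]{Gr}.

Divide $\Lambda$ into cubes of even side $n$, indexed by $\Lambda_K$. In each regular cube $c$, let $v(c)$ be a vertex of the crossing cluster. Call an edge $cc'$ of $\Lambda_K$ \emph{sound} if the two cubes are regular, and so is the cube of side $n$ halfway between them. Both crossing clusters then meet the crossing cluster of the middle cube. So $v(c)$ and $v(c')$ are joined, inside the two cubes, by an open path of length at most $L=2n^d$. Soundness has a range of dependence that does not grow with $n$. Hence the edges that are not sound form a $q_n$-rare set, with $q_n\to0$.

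In the proof of Theorem \ref{teo:frame}, the constants $k_0$, $\delta$ and $q$ can be chosen independently of $L$; only $\tau$ depends on it. We may therefore take $q$ for $\eta=\frac18$, then fix $n$ so that $q_n$ is sufficiently small, and only then choose $\tau$.

An open edge belongs to at most $2d$ of the chosen paths. Split off from its coupling $2d$ parallel bonds of weight $e^{-\beta_0U/(2d)}$, so that the paths use disjoint bonds. Use a path as a link if all its times are at most $\tau$. As in (a), for large $\beta_0$ the defective sites are $q$-rare. By Theorem \ref{teo:frame}, the mean of $Q(u_{v(c)})\cdot Q(u_{v(c')})$, set to $0$ when a vertex is missing, is at least $\frac12$ for all $c,c'\in\Lambda_K$. All other pairs of sites have nonnegative correlation, by Lemma \ref{lema:mono}(i). Summing over pairs and dividing by $|\Lambda|^2$ gives the bound. \qed

\end{document}
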